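\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathcal{Z}}
\def\U{\mathcal{U}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\H{\mathcal{H}}
\def\S{\mathcal{S}}
\def\d{\,\mathrm{d}}
\def\eps{\varepsilon}

\title[Infinite multisolitons of 3D Hartree]{Infinite multisolitons and elliptic type motions for the gravitational Hartree equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $H^1$ solutions of the three-dimensional gravitational Hartree equation that converge to a sum of countably many ground states whose centers obey Newton's equations. A sequence of masses $\mu_j$ and limit velocities $v_j$, repetitions allowed, occurs if and only if $\sum \mu_j(1+|v_j|^2)<\infty$. With the help of infinitely many solitons of arbitrarily small total mass, we also make $m$ given solitons follow an adiabatic dilation of any bounded $m$-body orbit that stays away from collisions. In particular, two solitons can revolve around each other forever. These results extend the existence theorems of Krieger--Martel--Rapha\"el and Wu.
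\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
We study the gravitational Hartree equation
\begin{equation}\label{hartree}
iu_t+\Delta u-\phi_{|u|^2}u=0,\qquad \phi_\varrho=-\frac1{4\pi|x|}*\varrho,\qquad x\in\R^3 .
\end{equation}
It is globally well-posed in $H^1$, with uniqueness in $L^\infty_tH^1_x$ \cite{Caz}. The $L^2$ norm and the Hamiltonian
\[
\H(u)=\frac12\int|\nabla u|^2+\frac14\int\phi_{|u|^2}|u|^2
\]
are conserved, and together they bound the $H^1$ norm.

Let $Q$ be the ground state, the positive radial solution of $\Delta Q-\phi_{Q^2}Q=Q$ \cite{Lieb}. It decays exponentially, and so do its derivatives. To a scale $\lambda_j>0$, a center $\alpha_j(t)$ and a phase $\gamma_j(t)$ we attach the soliton $R_j$ and its mass $\mu_j$:
\[
Q_j(y)=\frac1{\lambda_j^2}Q\Big(\frac y{\lambda_j}\Big),\quad
R_j=Q_j(x-\alpha_j)e^{i\gamma_j+\frac i2\dot\alpha_j\cdot(x-\alpha_j)},\quad
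\mu_j=\frac{\|Q_j\|_{L^2}^2}{2\pi}=\frac{\|Q\|_{L^2}^2}{2\pi\lambda_j}.
\]

For local nonlinearities, solutions approaching a finite sum of solitons go back to Merle \cite{Merle} and Martel--Merle \cite{MM}. Infinite sums were obtained by Le Coz--Li--Tsai \cite{LLT} for Schr\"odinger equations at large relative speeds, and by Gassot--G\'erard \cite{GG} for the integrable Benjamin--Ono equation. For \eqref{hartree} the solitons attract each other at long range, so their centers do not move freely.

\subsection{The many body problem}
Let $J=\{1,\dots,m\}$ or $J=\N=\{1,2,\dots\}$, and write $\alpha_{jk}=\alpha_j-\alpha_k$. The law for the centers is
\begin{equation}\label{newton}
\ddot\alpha_j=F_j(\alpha):=-\sum_{k\ne j}\mu_k\frac{\alpha_{jk}}{|\alpha_{jk}|^3},\qquad j\in J.
\end{equation}
A path is \textbf{expansive} if $|\alpha_{jk}(t)|\to\infty$ as $t\to+\infty$ for all $j\neq k$. For finite $J$ these motions have the following structure; see also \cite[Section 1]{Wu4}.

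\begin{thm*}[Marchal--Saari \cite{MS}; Wang--Yu \cite{WY}]
If $J$ is finite, an expansive solution of \eqref{newton} satisfies $\alpha_j=v_jt+a_jt^{2/3}+o(t^{2/3})$, where $a_j\ne a_k$ whenever $j\neq k$ and $v_j=v_k$.
\end{thm*}

We say that a $C^1$ path $(\alpha_j)_{j\in J}$ \textbf{carries a multisoliton} if there are $C^1$ phases $\gamma_j$ and a solution $u\in C(\R;H^1)$ of \eqref{hartree} such that $\sum_jR_j$ converges in $H^1$ uniformly for large $t$, and
\[
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j\in J}R_j(t)\Big\|_{H^1}=0 .
\]

Krieger--Martel--Rapha\"el \cite{KMR} constructed two-solitons of hyperbolic type, and of parabolic type with equal masses. Wu \cite[Theorem 1]{Wu} proved that the motions above carry multisolitons for every finite $m$, provided that the remainder is $o(t^{1/3+})$ and that $\lambda_j=\lambda_k$ whenever $v_j=v_k$. Further trajectories are supplied by \cite{Wu2}, and the four-dimensional equation is treated in \cite{GSW,SW}. All these results concern finitely many solitons on escaping orbits. It was asked in \cite{Wu} whether multisolitons with interactions of elliptic type exist. In \cite{Wu3}, two solitons are shown to follow a Kepler ellipse of large size $r$ for a time of order $r^2$.

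\subsection{The main results}
The first theorem extends \cite[Theorem 1]{Wu} to countably many solitons, with no equality required between the masses. Below, $\kappa$ and $\nu$ are small positive absolute constants.

\begin{thm}\label{thm1}
Let $X=(X_j)_{j\in J}$ solve \eqref{newton} on a half-line, with $|\dot X_j|\le c_j$ and $\sum\mu_j(1+c_j^2)<\infty$. Let $\theta>\frac23$, and let $1\le D_1<D_2<\cdots$ satisfy $j+\lambda_j+c_j=O(D_j^\kappa)$. Suppose that
\[
|X_{jk}(t)|\ge(t+D_k)^\theta
\]
for all but finitely many pairs $j<k$, and that $t^{-2/3}X_{jk}$ has a nonzero limit for each remaining pair. Then $X$ carries a multisoliton.
\end{thm}

Every finite expansive motion satisfies these hypotheses for large $t$, with $D_j=j$. The second theorem determines exactly which masses and velocities occur in an infinite multisoliton.

\begin{thm}\label{thm2}
Let $\lambda_j>0$ and $v_j\in\R^3$, $j\in\N$, be arbitrary. There is an expansive solution of \eqref{newton} with $\dot\alpha_j\to v_j$ that carries a multisoliton if and only if
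\begin{equation}\label{finite}
\sum_j\mu_j(1+|v_j|^2)<\infty .
\end{equation}
\end{thm}

The third theorem shows that infinitely many light solitons can steer $m$ given ones along an almost arbitrary path at the parabolic scale.

\begin{thm}\label{thm3}
Let $m\ge2$, $\lambda_1,\dots,\lambda_m>0$ and $\eta>0$. Let $X_1,\dots,X_m$ be $C^2$ paths with $\dot X_j\to0$ and, for large $t$,
\[
|X_{jk}|\ge t^{\frac23-\nu}\quad(j\ne k),\qquad |\ddot X_j|\le t^{-\frac43+\nu}.
\]
Then there are scales $(\lambda_j)_{j>m}$ and an expansive path $(\alpha_j)_{j\in\N}$ which carries a multisoliton $u$ and solves \eqref{newton} up to an error $t^{-5/2}$, such that for large $t$
\[
\max_{j\le m}\big(|\alpha_j-X_j|+t|\dot\alpha_j-\dot X_j|\big)\le t^{\frac23-3\nu},\qquad
\Big\|u(t)-\sum_{j\le m}R_j(t)\Big\|_{H^1}\le\eta .
\]
\end{thm}

\begin{cor}\label{cor}
Let $Y(s)$, $s\ge0$, be a bounded solution of the $m$-body problem whose mutual distances are bounded below. Put $a(t)=t^{(2-\nu)/3}$ and $s(t)=\frac2\nu t^{\nu/2}$, so that $\dot s=a^{-3/2}$. There is a multisoliton as in Theorem \ref{thm3} with
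\[
\alpha_j=a\,\big(Y_j(s)+o(1)\big),\qquad\dot\alpha_j=a^{-1/2}\big(Y_j'(s)+o(1)\big),\qquad j\le m .
\]
\end{cor}

Indeed, $Y'$ and $Y''$ are bounded, so $X=aY(s)$ has $\ddot X=O(a^{-2})$, and $\dot a=o(a^{-1/2})$.

\begin{rmk}\

1. In Theorem \ref{thm2} the velocities may be dense, or all equal, and the masses may decay as slowly as \eqref{finite} permits. In particular, a resolution into finitely many solitary waves and a dispersive remainder fails for some $H^1$ solutions of \eqref{hartree}.

2. Let $Y$ be a Kepler ellipse in Corollary \ref{cor}. Then the Kepler energy of the pair is negative for all large times, its eccentricity converges to that of $Y$, and it completes infinitely many revolutions. The relative growth of the orbit during one revolution tends to zero. So interactions of elliptic type do occur among infinite multisolitons.

3. We do not decide whether they occur with finitely many solitons, or on an orbit of bounded size. We also do not know how far the separation hypothesis of Theorem \ref{thm1} can be relaxed.
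\end{rmk}

The proofs in \cite{KMR,Wu} rest on approximate solutions of high order and on localized conservation laws. We keep their backward compactness scheme, which comes from \cite{Merle,MM}, and replace both tools. Section \ref{sec2} constructs a quadratic form which is conserved by the linearized flow and equals the squared $L^2$ norm away from the soliton. Forms of this kind can be glued without cutoffs, whatever the scales and velocities. Section \ref{sec3} reduces the theorems to solving \eqref{newton} with a continuous perturbation of size $t^{-5/2}$, and Section \ref{sec4} proves the estimate behind this reduction. Sections \ref{sec5}--\ref{sec7} solve the three resulting problems in celestial mechanics.

\section{The linearized flow}\label{sec2}

Write $(u,v)=\mathrm{Re}\int u\bar v$, $\|\cdot\|=\|\cdot\|_{L^2}$ and $\Lambda=2+y\cdot\nabla$. In this section functions are real. The operators
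\[
L_-=-\Delta+1+\phi_{Q^2},\qquad L_+a=L_-a+2\phi_{Qa}Q
\]
satisfy
\begin{equation}\label{kernel}
L_-Q=0,\quad L_-(yQ)=-2\nabla Q,\quad L_+\nabla Q=0,\quad L_+\Lambda Q=-2Q .
\end{equation}
Also $(Q,\Lambda Q)=\frac12\|Q\|^2$ and $(y_iQ,\partial_lQ)=-\frac12\delta_{il}\|Q\|^2$. We use the following consequence of Lenzmann's nondegeneracy theorem \cite{Len}, proved in \cite[Lemma 4.4]{Wu}:
\begin{equation}\label{coer}
(L_+a,a)\ge c\|a\|_{H^1}^2\ \text{ if }a\perp Q,yQ;\qquad (L_-b,b)\ge c\|b\|_{H^1}^2\ \text{ if }b\perp\Lambda Q.
\end{equation}
For a small $\delta_0>0$, let $\omega=e^{\delta_0\langle y\rangle}$ and let $\Z$ be the space with norm $\|\omega\psi\|_{H^1}$. We may assume $\omega Q\in\Z$.

\begin{prop}\label{bog}
There are bounded symmetric operators $G_\pm\ge0$ on $L^2$ such that:
\begin{enumerate}
\item $K_\pm=G_\pm-1$ is bounded from $L^2$ to $\Z$;
\item $(G_+a,L_-b)=(L_+a,G_-b)$ for $a,b\in H^1$;
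\item $G_-Q=0$, $G_-(yQ)=0$, and
\begin{align*}
(G_+a,a)&\ge c\|a\|^2-C|(a,Q)|^2-C|(a,yQ)|^2,\\
(G_-b,b)&\ge c\|b\|^2-C|(b,\Lambda Q)|^2-C|(b,\nabla Q)|^2 .
\end{align*}
\end{enumerate}
Moreover, for every traceless quadratic form $H(y)$ there is $z\in\Z$, linear in $H$, with $L_+z=HQ$.
\end{prop}

The form $(G_+a,a)+(G_-b,b)$ is the number of quasiparticles in Bogoliubov's theory. The operator $G$ below is familiar from the diagonalization of quadratic Hamiltonians; see \cite{GS,NNS}. What we need in addition is the localization (1).

\begin{proof}
Let $E=\mathrm{span}(\Lambda Q,\nabla Q)$ and $E'=\mathrm{span}(Q,yQ)$. Their pairing is nondegenerate. Let $\Pi$ be the projection onto $(E')^\perp$ along $E$; then $\Pi^*$ projects onto $E^\perp$ along $E'$. By \eqref{kernel}, $L_+\Pi=\Pi^*L_+$ and $L_-\Pi^*=\Pi L_-$. Set
\[
A=L_+\Pi+(1-\Pi^*)(1-\Pi),\qquad B=L_-\Pi^*+(1-\Pi)(1-\Pi^*).
\]
These operators are self-adjoint with domain $H^2$, and their forms are equivalent to $\|\cdot\|_{H^1}^2$ by \eqref{coer}. They satisfy $A\Pi=\Pi^*A=L_+\Pi$ and $B\Pi^*=\Pi B=L_-\Pi^*$.

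Let $S>0$ be the self-adjoint operator with domain $H^2$ defined by $\|Sv\|^2=(AB^{1/2}v,B^{1/2}v)$. Then $cB^2\le S^2\le CB^2$, so $cB\le S\le CB$ by operator monotonicity of the square root. Hence
\[
G=B^{-1/2}SB^{-1/2}
\]
satisfies $c\le G\le C$. It is an isomorphism of $H^1$, and by duality of $H^{-1}$, and $GBG=A$. The operator $B^{1/2}\Pi^*B^{-1/2}=B^{-1/2}\Pi B^{1/2}$ is an orthogonal projection that commutes with $S^2$, hence with $S$. This gives $G\Pi=\Pi^*G$. Define
\[
G_+=G\Pi=\Pi^*G\Pi,\qquad G_-=G^{-1}\Pi^*=\Pi G^{-1}\Pi^* .
\]
Then (3) is immediate, and (2) follows from $G_+L_-=GB\Pi^*=AG^{-1}\Pi^*=L_+G_-$.

To prove (1), let $K=G-1$. The identity $GBG=A$ reads $BK+KBG=A-B$. For $v\in H^1$, the function $v(s)=B^{1/2}e^{-sS}B^{-1/2}v$ solves $v'=-BGv$, and $\|v(s)\|\le Ce^{-cs}\|v\|$ because $S$ and $B$ are comparable. Differentiating $e^{-sB}Kv(s)$, we obtain
\begin{equation}\label{sylv}
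Kv=\int_0^\infty e^{-sB}(A-B)v(s)\d s .
\end{equation}
Now $A-B$ is the sum of $v\mapsto2\phi_{Qv}Q$ and a finite rank operator with exponentially decaying kernel, so $\|\omega(A-B)v\|\le C\|v\|$. Also, $\omega B\omega^{-1}-B\to0$ in $\mathcal L(H^1,L^2)$ as $\delta_0\to0$. So for small $\delta_0$ the form of $\omega B\omega^{-1}$ is coercive on $H^1$, and the associated analytic semigroup gives $\|e^{-sB}v\|_\Z\le Cs^{-1/2}\|\omega v\|$. By \eqref{sylv}, $K$ is bounded from $L^2$ to $\Z$. The same holds for $K_+=K\Pi-(1-\Pi)$ and $K_-=-KG^{-1}\Pi^*-(1-\Pi^*)$.

Finally, $HQ\perp E$, so $z=A^{-1}(HQ)$ satisfies $\Pi z=z$ and $L_+z=HQ$. It lies in $\Z$ because $\omega A\omega^{-1}$ is coercive too.
\end{proof}

\section{Reduction of the problem}\label{sec3}

\subsection{Uniform estimates}
In this section and the next, we fix $M\ge1$ and sequences $\lambda_j,c_j$ and $1\le D_1<D_2<\cdots$ such that
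\begin{equation}\label{data}
\sum_{j\in J}\mu_j(1+c_j^2)\le M,\qquad j+\lambda_j+c_j\le MD_j^\kappa .
\end{equation}
Constants may depend on $M$. We denote by $F^n$ the force in \eqref{newton} for the first $n$ bodies alone.

\begin{defn}
A $C^1$ path is \textbf{separated} if $|\dot\alpha_j|\le c_j$ for all $j$, and $|\alpha_{jk}(t)|\ge(t+D_k)^{0.64}$ for all $j<k$.
\end{defn}

On a separated path, exponential decay gives $|(R_j,R_k)_{H^1}|\le C(t+D_k)^{-1}$ for $j<k$. Thus for every set of indices $I$,
\begin{equation}\label{orth}
\bigg|\Big\|\sum_{j\in I}R_j\Big\|_{H^1}^2-\sum_{j\in I}\|R_j\|_{H^1}^2\bigg|\le C\sum_{k\in I}\frac k{t+D_k},\qquad \|R_j\|_{H^1}^2\le C\mu_j(1+c_j^2).
\end{equation}
By \eqref{data}, $\sum R_j$ is bounded and convergent in $H^1$, uniformly in time, in the phases and in the separated path.

\begin{prop}\label{unif}
There is $T_*(M)$ with the following property. Let $T_0\ge\max(T_*,D_1)$, $n\in J$ and $T>\max(T_0,D_n^{1/10})$. There is a continuous map $f$ from the collision-free paths in $C^1([T_0,T];\R^{3n})$ to $L^\infty([T_0,T];\R^{3n})$, with $|f_j[\alpha](t)|\le t^{-5/2}$, such that every separated solution of
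\begin{equation}\label{pert}
\ddot\alpha=F^n(\alpha)+f[\alpha]\quad\text{on }[T_0,T]
\end{equation}
admits Lipschitz phases $\gamma_j$ for which the solution of \eqref{hartree} with $u(T)=\sum_{j\le n}R_j(T)$ satisfies
\begin{equation}\label{out}
|(u(t)-R_j(t),R_j(t))|\le t^{-1},\qquad|\dot\gamma_j(t)|\le t\qquad\text{for }\max(T_0,D_j^{1/10})\le t\le T.
\end{equation}
\end{prop}

We first explain how this proposition produces multisolitons.

\begin{prop}\label{limit}
Fix $T_0$ as above. Let $\alpha^i$ be separated solutions of \eqref{pert} with $n=n_i\to|J|$ and $T=T_i\to\infty$, and assume $\sup_i|\alpha_j^i(T_0)|<\infty$ for each $j$. Along a subsequence, each $\alpha^i_j$ converges in $C^1_{\rm loc}$. The limit $\alpha$ is separated, solves \eqref{newton} up to an error $t^{-5/2}$, and carries a multisoliton. Every separated path $X$ with $|X_j-\alpha_j|+|\dot X_j-\dot\alpha_j|\to0$ for each $j$ also carries a multisoliton.
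\end{prop}

\begin{proof}[Proof of Proposition \ref{limit} by Proposition \ref{unif}]
We have $|\ddot\alpha_j^i|\le Ct^{-1.28}$. This gives the subsequence, and shows that $v_j=\lim\dot\alpha_j$ exists and that $\dot\alpha^i_j(T_i)\to v_j$. The equation passes to the limit by dominated convergence. By \eqref{out}, we may assume that $e^{i\gamma_j^i}$ converges locally uniformly for $t\ge\max(T_0,D_j^{1/10})$. We extend the limiting phase by a constant to earlier times.

The solutions $u^i$ are bounded in $L^\infty H^1$, and their time derivatives in $L^\infty H^{-1}$. So we may assume $u^i(t)\rightharpoonup u(t)$ in $H^1$ for all $t$. By local compactness and the decay of the kernel, $\phi_{|u^i|^2}\to\phi_{|u|^2}$ pointwise and boundedly. Hence $u$ solves \eqref{hartree}, and $u\in C(\R;H^1)$ by uniqueness.

Let $R=\sum R_j$, and put
\[
\mathcal M_\infty=\sum_j\|Q_j\|^2,\qquad\H_\infty=\sum_j\Big(\H(Q_j)+\frac18|v_j|^2\|Q_j\|^2\Big).
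\]
Finite sums decouple at large times, and the tails are uniformly small by \eqref{orth}. Hence $(\mathcal M_\infty,\H_\infty)$ is the limit of $(\|u^i\|^2,\H(u^i))$ as $i\to\infty$, and of $(\|R(t)\|^2,\H(R(t)))$ as $t\to\infty$. In particular $\|u\|^2\le\mathcal M_\infty$. By \eqref{out}, $(u(t),R(t))\to\mathcal M_\infty$. Therefore $\|u(t)-R(t)\|\to0$ and $\|u\|^2=\mathcal M_\infty$.

It follows that $u^i(T_0)\to u(T_0)$ in $L^2$. The potential energy is uniformly $L^2$-continuous on bounded subsets of $H^1$. So $\H(u)\le\H_\infty$, and then
\[
\limsup_{t\to\infty}\big(\|\nabla u(t)\|^2-\|\nabla R(t)\|^2\big)\le0 .
\]
Moreover $(\nabla(u-R),\nabla R)\to0$, since each $R_j$ is bounded in $H^2$ and the tails are small in $H^1$. Thus $\|u-R\|_{H^1}\to0$.

Again by \eqref{orth}, this convergence survives an $o(1)$ change in the parameters of each soliton, as long as the path is separated. We can therefore smooth the phases, and replace $\alpha$ by $X$.
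\end{proof}

\subsection{Modulation estimates}
We now define $f$. Let $\tau_j=D_j^{1/10}$, and call $j\le n$ \emph{active} at time $t$ if $\tau_j\le t$. The inactive solitons are very far from the active ones, and we cut them off. Fix a smooth radial nonincreasing $\chi_0$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Set $\chi_n=1$ and
\[
\chi_k(x)=1-\prod_{j\le k}\Big(1-\chi_0\big(\tau_{k+1}^{-5}(x-\alpha_j(T_0))\big)\Big),\qquad1\le k<n .
\]
Then $\chi_1\le\dots\le\chi_n$. Let $\chi=\chi_k$ at the times when exactly $k$ indices are active.

Given a collision-free path $\alpha$, put $\gamma_j(T)=0$; this determines $u$. Write
\[
\U_jv(x)=e^{i\gamma_j+\frac i2\dot\alpha_j\cdot(x-\alpha_j)}v(x-\alpha_j),\qquad\eps=\chi u-\sum_{j\text{ active}}R_j,
\]
and for active $j$,
\[
\eps_j=\U_j^{-1}\eps=a_j+ib_j,\qquad p_j=(a_j,Q_j),\qquad q_j=(b_j,\nabla Q_j),
\]
with $a_j,b_j$ real. The active phases are defined by solving, backward in time, the Lipschitz system
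\begin{equation}\label{phase}
\dot\gamma_j=\frac1{\lambda_j^2}+\frac{|\dot\alpha_j|^2}4+\sum_{k\le n,\,k\ne j}\frac{\mu_k}{2|\alpha_{jk}|}+g_j,\qquad g_j=\frac{4p_j}{\lambda_j^2\|Q_j\|^2}.
\end{equation}
The sum is the interaction shift of \cite{Wu3}. For active $j$, let $f_j[\alpha](t)$ be the nearest point to $4q_j/\|Q_j\|^2$ in the closed ball of radius $t^{-5/2}$. For inactive $j$, let $f_j=0$. The map $f$ is continuous by well-posedness, since the times $\tau_j$ do not depend on $\alpha$.

\begin{prop}\label{boot}
Let $\kappa$ be small and $T_*(M)$ large. Let $\alpha$ be a separated solution of \eqref{pert}. If on $[T',T]\subset[T_0,T]$ we have, for active $j$,
\begin{equation}\label{ba}
\|\eps\|\le t^{-3/2},\qquad|p_j|\le t^{-1.95},\qquad4|q_j|\le\|Q_j\|^2t^{-5/2},
\end{equation}
then the same bounds hold with an extra factor $\frac12$, on $[T',T]$ and for the left limits at $T'$.
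\end{prop}

\begin{proof}[Proof of Proposition \ref{unif} by Proposition \ref{boot}]
The quantities in \eqref{ba} vanish at $T$. They are right-continuous, and continuous away from the $\tau_k$. So \eqref{ba} holds on $[T_0,T]$. Now \eqref{out} follows from \eqref{phase} and from $(u-R_j,R_j)=p_j+O(t^{-10})$.
\end{proof}

\section{Estimates of the modulation}\label{sec4}

We prove Proposition \ref{boot}. Sums run over active indices unless stated otherwise. We write $A\lesssim B$ or $A=O(B)$ for $|A|\le C(M)t^{C_0\kappa}B$ with an absolute constant $C_0$. At the end, $\kappa$ is chosen so that all the exponents $C_0\kappa$ are below $0.01$. By \eqref{data}, for active $j$,
\[
j+\lambda_j+\lambda_j^{-1}+c_j\lesssim1 .
\]
When they act in the $j$-th frame, $L_\pm,G_\pm,K_\pm$ denote the operators of Section \ref{sec2} rescaled to $Q_j$, and $\Z_j$ is the rescaled space. Rescaling costs only factors $O(1)$. Note that $L_+\Lambda Q_j=-2\lambda_j^{-2}Q_j$, and that $f_j=4q_j/\|Q_j\|^2$ by \eqref{ba}.

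Let $d=t^{0.64}$. The balls $\mathcal B_j=B(\alpha_j,d/4)$ are disjoint. A function of norm $O(1)$ in $\Z_j$ has $L^2$ norm $O(t^{-10})$ on $|y|\ge d/4$, even after multiplication by $\langle y\rangle^3$.

\subsection{The equation for the error}
Let $\Phi=\phi_{|u|^2}$. A direct computation gives
\[
(i\partial_t+\Delta-\Phi)\U_j=\U_j\big(i\partial_t-L_--2\phi_{Q_ja_j}-W_j\big),
\]
where $W_j$ is the real potential
\[
W_j(y)=\Phi(y+\alpha_j)-\phi_{Q_j^2}-2\phi_{Q_ja_j}+\dot\gamma_j-\lambda_j^{-2}-\tfrac14|\dot\alpha_j|^2+\tfrac12\ddot\alpha_j\cdot y .
\]

\begin{lem}\label{pot}
We have $W_j=H_j+g_j+\frac12f_j\cdot y+\widetilde W_j$, where $H_j$ is a traceless quadratic form and
\[
|H_j|\lesssim t^{-1.92},\qquad|\dot H_j|\lesssim t^{-2.56},\qquad\|\widetilde W_j\psi\|\lesssim t^{-2.56}\|\psi\|_{\Z_j}.
\]
\end{lem}

\begin{proof}
Write $|u|^2=\sum_k\big(|R_k|^2+2\mathrm{Re}(\bar R_k\eps)\big)+\varrho$, with
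\[
\varrho=|\eps|^2+\sum_{k\ne l}R_k\bar R_l+(1-\chi^2)|u|^2 .
\]
Since $|\alpha_j(t)-\alpha_j(T_0)|\le t^2$, we have $\chi=1$ on $B(\alpha_j,t^5/2)$. Hence $\|\langle x-\alpha_j\rangle^{-1}\varrho\|_{L^1}\lesssim t^{-3}$. Hardy's inequality and $\langle z\rangle\le\langle y\rangle+|y-z|$ give
\[
\big\||y-z|^{-1}\psi\big\|_{L^2_y}\le C\langle z\rangle^{-1}\|\langle y\rangle\psi\|_{H^1}.
\]
So $\|\phi_\varrho(\cdot+\alpha_j)\psi\|\lesssim t^{-3}\|\psi\|_{\Z_j}$.

The other terms are $O(\langle y\rangle^2)$, so it suffices to estimate them for $|y|\le d/4$. There, for $k\ne j$, Newton's theorem and Taylor's formula give
\begin{align*}
\phi_{Q_k^2}(y+\alpha_{jk})&=-\frac{\mu_k}{2|y+\alpha_{jk}|}+O(t^{-10}),\\
\phi_{Q_ka_k}(y+\alpha_{jk})&=O\big(|p_k|d^{-1}+\|\eps\|d^{-2}+t^{-10}\big)=O(t^{-2.59}).
\end{align*}
An inactive body is at distance at least $t^{6.4}$ from $\alpha_j$. Up to an error $O(t^{-6})$, the point potentials therefore add up to the harmonic function $-\sum_{k\le n,\,k\ne j}\mu_k/(2|y+\alpha_{jk}|)$. Its Taylor terms of degrees $0$ and $1$ are cancelled by \eqref{phase} and \eqref{pert}. Let $H_j$ be the term of degree $2$. Then $|H_j|\lesssim d^{-3}$ and $|\dot H_j|\lesssim d^{-4}$, and the remainder is $O(d^{-4}|y|^3)$.
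\end{proof}

Between the times $\tau_k$,
\begin{equation}\label{eq}
(i\partial_t+\Delta-\Phi)\eps=[\Delta,\chi]u+\sum_k\U_kS_k,\qquad S_k=(2\phi_{Q_ka_k}+W_k)Q_k .
\end{equation}
Since $\|u\|_{H^1}\le C$, we have $\|[\Delta,\chi]u\|\lesssim t^{-5}$. By Lemma \ref{pot},
\[
\|(2\phi_{Q_ja_j}+W_j)\psi\|\lesssim t^{-3/2}\|\psi\|_{\Z_j},
\]
and in particular $\|\omega(\cdot/\lambda_k)S_k\|\lesssim1$. Thus in the $j$-th frame \eqref{eq} becomes
\begin{equation}\label{eqj}
\partial_t\eps_j=L_-b_j-i(L_+a_j+W_jQ_j)+e_j,\qquad|(e_j,\psi)|\lesssim t^{-3}\|\psi\|_{\Z_j}.
\end{equation}
Here $e_j$ collects $-i(2\phi_{Q_ja_j}+W_j)\eps_j$, the commutator, and the terms with $k\neq j$. The function $\eps_j$ is continuous in $H^1$, and $\langle y\rangle^{-1}\eps_j$ is Lipschitz in $H^{-1}$. This justifies the differentiations below.

At a time $t=\tau_k>T_0$, we have $|\alpha_{kl}|\ge t^{6.4}$ for all $l\ne k$. Let $\vartheta=\chi_{k-1}/\chi_k\in[0,1]$, with $0/0=0$. Then $\vartheta=1$ on $\mathcal B_j$ for $j<k$, and $\vartheta=0$ on $\mathcal B_k$. Consequently
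\begin{equation}\label{jump}
\|\eps(\tau_k^-)-\vartheta\eps(\tau_k)\|\lesssim\tau_k^{-10}.
\end{equation}
For $j<k$, the pairing of $\eps_j$ with a function of norm $O(1)$ in $\Z_j$ therefore jumps by $O(\tau_k^{-10})$. Since $k\le M\tau_k^{10\kappa}$, jumps of this size over all $\tau_k\ge t$ add up to $O(t^{-8})$. They do not affect the integrations that follow.

\subsection{Control of the parameters}
Test \eqref{eqj} against $Q_j$, $i\nabla Q_j$, $yQ_j$ and $i\Lambda Q_j$. Use \eqref{kernel}, Lemma \ref{pot}, and $H_jQ_j\perp\nabla Q_j,\Lambda Q_j$. This gives
\begin{align*}
\dot p_j&=O(t^{-3}),\\
\dot q_j&=\tfrac14\|Q_j\|^2f_j+O(t^{-2.56})=q_j+O(t^{-2.56}),\\
\tfrac{\mathrm d}{\mathrm dt}(a_j,yQ_j)&=-2q_j+O(t^{-3}),\\
\tfrac{\mathrm d}{\mathrm dt}(b_j,\Lambda Q_j)&=2\lambda_j^{-2}p_j-\tfrac12\|Q_j\|^2g_j+O(t^{-2.56})=O(t^{-2.56}).
\end{align*}
All four quantities vanish at $T$. The second equation is damped backward in time, with kernel $e^{t-s}$ for $s\ge t$. Integrating, we get
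\begin{equation}\label{modes}
|p_j|\lesssim t^{-2},\qquad|q_j|\lesssim t^{-2.56},\qquad|(a_j,yQ_j)|+|(b_j,\Lambda Q_j)|\lesssim t^{-1.56}.
\end{equation}
This improves the last two bounds in \eqref{ba}.

\subsection{Control of the error}
Let $z_j$ solve $L_+z_j=H_jQ_j$ as in Proposition \ref{bog}. Then $\|z_j\|_{\Z_j}\lesssim t^{-1.92}$ and $\|\dot z_j\|\lesssim t^{-2.56}$. Define
\[
\K_j(\eps)=(K_+a_j,a_j)+(K_-b_j,b_j),\qquad\G=\|\eps\|^2+\sum_j\big(\K_j(\eps)+2(a_j,G_+z_j)\big).
\]
Since $K_\pm$ are symmetric and map $L^2$ to $\Z_j$,
\begin{equation}\label{loc}
\K_j(\eps)=\K_j(1_{\mathcal B_j}\eps)+O(t^{-10}).
\end{equation}
Apply Proposition \ref{bog}(3) to each $\U_j^{-1}(1_{\mathcal B_j}\eps)$, and use \eqref{modes} and the disjointness of the balls. We obtain
\begin{equation}\label{lower}
c\|\eps\|^2\le\G+O(t^{-3.12}).
\end{equation}

Next, \eqref{eq} gives
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|\eps\|^2=-\sum_j(b_j,S_j)+O(t^{-5})=\sum_j\big((a_j,L_-b_j)-(b_j,L_+a_j+W_jQ_j)\big)+O(t^{-5}).
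\]
We differentiate the other terms of $\G$ by \eqref{eqj}; there $e_j$ contributes $O(t^{-4.5})$. Hence
\begin{align*}
\frac12\dot\G=\sum_j\Big(&(G_+a_j,L_-b_j)-(G_-b_j,L_+a_j)-(G_-b_j,W_jQ_j)\\
&+(L_-b_j,G_+z_j)+(a_j,G_+\dot z_j)\Big)+O(t^{-4.5}).
\end{align*}
By Proposition \ref{bog}(2), the first two terms cancel and the fourth equals $(G_-b_j,H_jQ_j)$. As $G_-$ annihilates $Q_j$ and $yQ_j$, we are left with
\[
\frac12\dot\G=\sum_j\big((a_j,G_+\dot z_j)-(G_-b_j,\widetilde W_jQ_j)\big)+O(t^{-4.5})=O(t^{-4.06}).
\]

At $t=\tau_k$ we have $\|z_k\|\lesssim t^{-19}$. So \eqref{jump}, \eqref{loc} and $G_\pm\ge0$ yield
\[
\G(\tau_k^-)-\G(\tau_k)\le-\|1_{\mathcal B_k}\eps\|^2-\K_k(1_{\mathcal B_k}\eps)+O(\tau_k^{-10})\le O(\tau_k^{-10}).
\]
Since $\G(T)=0$, it follows that $\G\le O(t^{-3.06})$. By \eqref{lower}, $\|\eps\|\lesssim t^{-1.53}$. Together with \eqref{modes} and \eqref{jump}, this proves Proposition \ref{boot}. \qed

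\section{Prescribed motions}\label{sec5}

From now on $O(\cdot)$ has its usual meaning. We solve \eqref{pert} by Schauder's theorem on closed convex subsets of $C^1([T_0,T];\R^{3n})$. Each map used below is continuous and has range bounded in $W^{2,\infty}$, so only the invariance of the set has to be checked.

\begin{proof}[Proof of Theorem \ref{thm1}]
Replace $c_j$ by $c_j+1$; then \eqref{data} holds for some $M$. Let the exceptional pairs lie in $\{1,\dots,m\}$. If $J$ is finite, take $n=|J|$ and any $T>T_0$. Otherwise take $n$ large and $T=D_n^{1/2}$. In both cases $|F_j^n(X)-F_j(X)|\le Ct^{-8/3}$ on $[T_0,T]$ for $j\le n$.

Use the $\ell^\infty$ norm in $j$. Since $3\theta>2$, we have $t^2DF^n(X(t))=A+o(1)$ as $t\to\infty$, uniformly in $n$. Here $A$ is a constant matrix involving only the first $m$ bodies. Choose $\sigma\in(0,\frac12)$ so that $z^2-z$ is not an eigenvalue of $A$ when $\mathrm{Re}\,z=-\sigma$. As in \cite{Wu,Wu2}, we use a Green function for $\ddot y=t^{-2}Ay+h$. In the variable $\log t$, the equation for $t^\sigma y$ has constant coefficients and no imaginary characteristic root. Extending $h$ by zero, we get a linear solution operator $y=\S h$ with
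\[
\sup t^\sigma(|y|+t|\dot y|)\le C\sup t^{2+\sigma}|h| ,
\]
where $C$ is independent of $n,T_0,T$. On the set $|y|+t|\dot y|\le t^{-\sigma}$, consider
\[
y\mapsto\S\big(F^n(X+y)-F(X)-t^{-2}Ay+f[X+y]\big).
\]
The argument of $\S$ is $o(t^{-2-\sigma})$, uniformly in $n$. So for large $T_0$ the set is invariant, and $X+y$ is separated. A fixed point gives a solution of \eqref{pert}, and Proposition \ref{limit} concludes the proof.
\end{proof}

\section{Prescribed masses and velocities}\label{sec6}

We prove Theorem \ref{thm2}. If the multisoliton exists, then $\limsup_{t\to\infty}\|\sum_{j\le n}R_j\|_{H^1}^2$ is bounded uniformly in $n$. It is at least $\sum_{j\le n}2\pi\mu_j(1+|v_j|^2/4)$, so \eqref{finite} is necessary.

For the converse, the difficulty is that infinitely many bodies may share one velocity. We place each such cluster on a line, where a comparison principle is available.

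\subsection{The approximate trajectory}
Write $\langle y,y'\rangle_\mu=\sum\mu_jy_j\cdot y'_j$, with norm $|y|_\mu$.

\begin{lem}\label{line}
For finitely many bodies on a line with initial positions $z_1<\dots<z_N$, there is exactly one collision-free solution $Z$ on $[0,\infty)$ with $\dot Z\to0$. Each $t^{-2/3}|Z_{jk}(t)|$ is nonincreasing. If the initial gaps are at least $1$, then $|Z_{jk}|\ge c(1+t)^{2/3}$ and $|\dot Z_j|\le C(1+t)^{-1/3}$, where $c,C$ depend only on the masses.
\end{lem}

\begin{proof}
The function $U=\sum_{j<k}\mu_j\mu_k/(z_k-z_j)$ is convex on the cone of ordered configurations. So the difference $w$ of two solutions satisfies $\langle\ddot w,w\rangle_\mu\ge0$, and $|w|_\mu$ is convex in $t$. If $w(0)=0$ and $w=o(t)$, then $w=0$. This proves uniqueness.

The gaps $r_k=Z_{k+1}-Z_k$ solve
\[
-\ddot r_k=\frac{\mu_k+\mu_{k+1}}{r_k^2}-\sum_{l\ne k,k+1}\mu_l\Big(\frac1{d_{kl}^2}-\frac1{(d_{kl}+r_k)^2}\Big),
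\]
where $d_{kl}$, the distance from body $l$ to the nearer end of the $k$-th gap, is a sum of other gaps. The right side is nondecreasing in $r_l$ for $l\ne k$. Therefore, if $r^-\le r^+$ are positive solutions on $[0,\infty)$, every initial value between $r^-(0)$ and $r^+(0)$ is taken by a solution lying between $r^-$ and $r^+$. To see this, apply monotone iteration on $[0,L]$ with the end value $r^-(L)$, and let $L\to\infty$.

A minimizer $b$ of $U+\frac19|z|_\mu^2$ on the cone (Moulton's configuration \cite{Mou}) gives the solution $t^{2/3}b$. Let $r^*(t)$ be its gaps, and take $r^\pm=r^*(\cdot+s_\pm)$ with $s_-$ small and $s_+$ large. Keeping the center of mass at rest, we get a solution with gaps of order $(1+t)^{2/3}$. Its acceleration is $O((1+t)^{-4/3})$ and its growth is sublinear, so $\dot Z\to0$. The uniform bounds follow because $s_-$ depends only on the masses when the initial gaps are at least $1$.

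Finally, let $\ell>1$. By uniqueness, $\ell^{-2/3}r(\ell t)$ is the solution with initial gaps $\ell^{-2/3}r(0)$. That solution can also be constructed with $r^+=r$. Hence $\ell^{-2/3}r(\ell t)\le r(t)$.
\end{proof}

Assume \eqref{finite}, and set $c_j=|v_j|+1$ and $M=1+\sum\mu_j(1+c_j^2)$. Write $j\sim k$ if $v_j=v_k$. Fix a unit vector $e$ parallel to no nonzero $v_j-v_k$. Given $D_1<\dots<D_n$, let $Z^n$ be obtained by applying Lemma \ref{line} to each class in $\{1,\dots,n\}$, with $Z_j^n(0)=D_j$. Put
\[
X_j^n=v_jt+Z_j^ne,\qquad\rho_k=t+D_k .
\]

\begin{lem}\label{ref}
For every large $D_1$, one can choose $D_2,D_3,\dots$ so that \eqref{data} holds and, for all $j<k\le n$ and $t\ge0$,
\[
|X^n_{jk}|\ge(1+\tfrac1n)\rho_k^{0.66}\quad\text{if }j\sim k,\qquad|X_{jk}^n|\ge\rho_k^{0.99}\quad\text{if }j\not\sim k .
\]
Moreover $|\dot Z_j^n|\le C\rho_1^{-0.32}\le1$.
\end{lem}

\begin{proof}
We prove the first inequality by induction, choosing $D_n\ge2D_{n-1}$ large. The bounds of Lemma \ref{line} for $Z^n$ do not depend on $D_n$. For $k<n$, they give the inequality for $t\ge L$, with $L$ independent of $D_n$. By compactness and uniqueness, they also show that $Z_j^n\to Z_j^{n-1}$ locally uniformly as $D_n\to\infty$, for $j<n$. This settles $t\le L$. For $k=n$, with constants independent of $D_n$,
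\[
|Z^n_{jn}|\ge\max\big(c(1+t)^{2/3},\ \tfrac12D_n-C(1+t)^{2/3}\big)\ge c'\rho_n^{2/3},
\]
which suffices for large $D_n$.

The velocity bound follows by integrating $|\ddot Z_j^n|\le M\rho_1^{-1.32}$. If $j\not\sim k$, projecting on $e$ and on $e^\perp$ gives
\[
|X_{jk}^n|\ge\max\big(\tfrac12D_k-(|v_{jk}|+2)t,\ |v_{jk}\times e|\,t\big)\ge c''\rho_k .
\]
Here $c''$ depends only on $v_1,\dots,v_k$ and $e$, so it suffices to take $D_k$ large.
\end{proof}

\subsection{The linearized system}
Take $T_0=D_1$ and $T=D_n$, and drop the superscript $n$. The constants below depend only on $M$. Split $F^n=F^{\rm in}+F^{\rm ex}$ into the forces within and between classes, so that $\ddot X=F^{\rm in}(X)$. For $y_j=\zeta_je+\eta_j$ with $\eta_j\perp e$,
\[
\mathcal Ly:=DF^{\rm in}(X)y=2(B\zeta)e-B\eta,\qquad(B\zeta)_j=\sum_{k\sim j,\,k\neq j}\frac{\mu_k\zeta_{jk}}{|Z_{jk}|^3}.
\]
The operator $B$ is symmetric and nonnegative for $\langle\cdot,\cdot\rangle_\mu$. By Lemma \ref{line}, $t^2B(t)$ is nondecreasing.

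\begin{lem}\label{solver}
There is a linear solution operator $y=\S h$ for $\ddot y=\mathcal Ly+h$, $\dot y(T)=0$, such that $\max_j|h_j|\le t^{-2.2}$ implies
\begin{equation}\label{sol}
|\zeta_j|\le C,\qquad|\eta|_\mu+|\bar\zeta|\le Ct^{-0.2},\qquad\int_{T_0}^Tt\big(|\dot\zeta|_\mu^2+\langle B\zeta,\zeta\rangle_\mu\big)\d t\le C .
\end{equation}
Here $\bar\zeta$ is the $\mu$-weighted mean over any class.
\end{lem}

\begin{proof}
Solve for $\eta$ with $\eta(T)=\dot\eta(T)=0$. The energy $\mathcal E=t^2(|\dot\eta|_\mu^2+\langle B\eta,\eta\rangle_\mu)$ satisfies $\dot{\mathcal E}\ge-2t|h|_\mu\sqrt{\mathcal E}$. So $t|\dot\eta|_\mu\le Ct^{-0.2}$, which gives the bound on $\eta$.

Solve the coercive problem $\ddot\zeta=2B\zeta+h\cdot e$ with $\zeta(T_0)=0$ and $\dot\zeta(T)=0$. Let $\beta(t)=\int_{T_0}^t\int_s^T\tau^{-2.2}\d\tau\d s$. Then $w_j=\pm\zeta_j-\beta$ satisfies $\ddot w\ge2Bw$ componentwise, with the same boundary conditions. Test with the positive part $w_+$. Since $\langle Bw,w_+\rangle_\mu\ge0$, we get $w_+=0$, that is, $|\zeta_j|\le\beta\le C$. Testing the equation with $t\zeta$ now gives the integral bound.

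Finally, subtract from $\zeta$ on each class the constant $\bar\zeta(T)$, which $B$ annihilates. The new mean has zero Cauchy data at $T$, and its second derivative is the mean of $h\cdot e$. So $|\bar\zeta|\le Ct^{-0.2}$.
\end{proof}

By \eqref{data}, the bounds \eqref{sol} imply $|y_k|\le C\mu_k^{-1/2}\le C\rho_k^{0.03}$.

\subsection{Proof of Theorem \ref{thm2}}
Let $\mathcal C=\{y:|y_k|\le\rho_k^{0.1}\text{ for all }k\le n\}$. For $y\in2\mathcal C$ and large $D_1$, Lemma \ref{ref} shows that $X+y$ has the distances required of a separated path. It also shows that
\[
\mathcal N(y)=F^{\rm in}(X+y)-F^{\rm in}(X)-\mathcal Ly\quad\text{satisfies}\quad|\mathcal N_j(y)|\le Ct^{-2.44}.
\]

\emph{Step 1: an exact motion.} For $y\in\mathcal C$, the force $h=F^{\rm ex}(X+y)$ satisfies
\[
|h_j|\le Ct^{-1.98},\qquad|h_{jk}|\le C|Z_{jk}|t^{-2.97}\quad(j\sim k).
\]
Let $\ddot\xi=h$ and $\dot\xi(T)=0$. Normalize $\xi$ so that $\xi(T)$ is constant on each class, and $\xi_j(T_0)=0$ for the first index $j$ of each class. The monotonicity in Lemma \ref{line} gives, for $j\sim k$,
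\[
|\xi_{jk}(t)|\le\int_t^Ts|h_{jk}|\d s\le C|Z_{jk}(t)|t^{-0.97}.
\]
Hence $|(\mathcal L\xi)_j|\le Ct^{-2.29}$. If $j$ is the first index of the class of $k$, then $|\xi_j|\le Ct^{0.02}$. Splitting the last integral at $s=D_k$ and using $|Z_{jk}(D_k)|\le3D_k$, we also find $|\xi_{jk}|\le CD_k^{0.03}$. Thus $|\xi_k|\le C\rho_k^{0.03}$.

For large $D_1$, the map $y\mapsto\xi+\S(\mathcal L\xi+\mathcal N(y))$ therefore preserves $\mathcal C$. A fixed point $y^0$ gives an exact solution $\hat\alpha=X+y^0$ of the $n$-body problem.

\emph{Step 2: the perturbed motion.} On $\mathcal C$, consider
\[
y\mapsto\S\big(f[\hat\alpha+y]+\mathcal N(y^0+y)-\mathcal N(y^0)+F^{\rm ex}(\hat\alpha+y)-F^{\rm ex}(\hat\alpha)\big).
\]
Each component of the argument is at most $Ct^{-2.44}$. So there is a fixed point $y$. It satisfies \eqref{sol}, and $\alpha=\hat\alpha+y$ solves \eqref{pert}. Both $\alpha$ and $\hat\alpha$ have velocity $\dot X(T)$ at time $T$, and accelerations $O(t^{-1.28})$. Hence
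\[
|\dot\alpha_j-v_j|+|\dot{\hat\alpha}_j-v_j|\le Ct^{-0.28}\le1,
\]
and both paths are separated.

\emph{Step 3: the limit.} Let $n\to\infty$. The positions at $T_0$ are bounded for each $j$. Along a subsequence, $\hat\alpha$ converges to a separated solution of \eqref{newton} with limit velocities $v_j$. By Proposition \ref{limit}, $\alpha$ converges to a path that carries a multisoliton. It remains to show that the limiting difference $y$ satisfies $y_j(t)\to0$ for each $j$.

The bounds \eqref{sol} pass to the limit, so $\eta_j\to0$. For distinct $j\sim k$ and $t\ge T_0$, monotonicity gives $|Z_{jk}|\le C_{jk}t^{2/3}$ uniformly in $n$. Hence
\[
\int_{T_0}^\infty\big(|t\dot\zeta_{jk}|^2+|\zeta_{jk}|^2\big)\frac{\mathrm dt}t<\infty ,
\]
and so $\zeta_{jk}\to0$. The $\zeta_k$ are uniformly bounded, so dominated convergence gives $\zeta_j-\bar\zeta\to0$ on each class. Thus $\zeta_j\to0$. By the last assertion of Proposition \ref{limit}, the exact solution carries a multisoliton. \qed

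\section{The elliptic case}\label{sec7}

We prove Theorem \ref{thm3}. The force needed to keep the $m$ heavy bodies near $X$ is supplied as a sequence of impulses. Each impulse comes from a light body which passes once, quickly, near a heavy one.

\subsection{The light bodies}
Let $\nu=\min(\kappa/20,10^{-4})$ and $\delta=\frac1{50}$. We label heavy bodies by $j\le m$ and light ones by $k\ge k_0$, where $k_0$ is large. Constants do not depend on $k_0$ or $n$. Set
\[
t_k=k^{1/(10\nu)},\qquad\mu_k=k^{-2}=t_k^{-20\nu},\qquad w_k=t_k^{-\frac13+\delta},\qquad\iota_k=t_k^{-\frac13-5\nu}.
\]
Then $t_{k+1}-t_k$ is comparable to $t_k^{1-10\nu}$. Take $D_j=j$, $D_k=t_k$ and $c_j=c_k=1$. After relabeling, \eqref{data} holds with $M$ independent of $k_0$. We work on $[T_0,T]=[t_{k_0},t_n]$ with the light bodies $k\le n$.

Body $k$ will pass near the heavy body $j(k)\equiv k\pmod m$ at time $t_k$. Consider the $m$ horizontal lines with polar angles $\pi i/m$, $0\le i<m$. One of them makes an angle at least $\pi/(2m)$ with each of the $m-1$ lines $\R X_{j\,j(k)}(t_k)$, $j\ne j(k)$. Rotate it horizontally by $1/k$, and let $\omega_k$ be a unit vector on the resulting line. For $k<l$, the lines $\R\omega_k$ and $\R\omega_l$ make an angle at least $ck^{-2}$.

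The unknown $y$ ranges over the convex set given by
\begin{equation}\label{set}
y_j(T_0)=0,\qquad|\dot y_j|\le t^{-\frac13-4\nu},\qquad|y_k|\le t_k^{-\delta/2}w_k|t-t_k| .
\end{equation}
Put $\alpha_j=X_j+y_j$. The missing force $h_j=\ddot X_j-F_j^m(\alpha_1,\dots,\alpha_m)$ is $O(t^{-4/3+2\nu})$. Let $e_3$ be the vertical unit vector, and define the impulse
\begin{equation}\label{imp}
P_k=(-1)^{\lfloor k/m\rfloor}\iota_ke_3+\int_{t_k}^{\min(t_{k+m},T)}h_{j(k)}\d t .
\end{equation}
The integral is $O(\iota_kt_k^{-3\nu})$. The alternating term keeps $P_k$ nearly vertical, so that the following quantities depend continuously on $y$:
\begin{gather*}
V_k=w_k\Big(\omega_k-\frac{\omega_k\cdot P_k}{e_3\cdot P_k}e_3\Big),\qquad b_k=\frac{2\mu_kP_k}{|V_k||P_k|^2},\\
\alpha_k(t)=\alpha_{j(k)}(t_k)+b_k+V_k(t-t_k)+y_k(t).
\end{gather*}
We have $b_k\perp V_k$ and $V_k=w_k(\omega_k+o(1))$, and $|b_k|$ is comparable to $t_k^{2/3-\delta-15\nu}$. The choice of $b_k$ ensures that
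\begin{equation}\label{kick}
\pi_k(t):=\mu_k\frac{b_k+V_k(t-t_k)}{|b_k+V_k(t-t_k)|^3}\quad\text{satisfies}\quad\int_\R\pi_k=P_k,\quad\int_\R|\pi_k|\le C\iota_k .
\end{equation}

\begin{lem}\label{dist}
For $y$ as in \eqref{set}, we have
\begin{align*}
|\alpha_{kj}|&\ge c\big(|b_k|+w_k|t-t_k|\big)&&\text{if }j=j(k),\\
|\alpha_{kj}|&\ge c\big(t_k^{2/3-\nu}+w_k|t-t_k|\big)&&\text{if }j\le m,\ j\ne j(k),\\
|\alpha_{kl}|&\ge(t+t_l)^{2/3}&&\text{if }k_0\le k<l.
\end{align*}
In particular, $\alpha$ has the distances required of a separated path.
\end{lem}

\begin{proof}
Since $|\dot\alpha_j|\le Ct^{-1/3+\nu}$, we have $|\alpha_j(t)-\alpha_j(t_k)|\le Ct_k^{-1/3+\nu}|t-t_k|$ for all $t$. Thus
\begin{equation}\label{rel}
\alpha_{kj}(t)=\alpha_{j(k)\,j}(t_k)+b_k+V_k(t-t_k)+O\big(t_k^{-\delta/2}w_k|t-t_k|\big).
\end{equation}
The first bound follows from $b_k\perp V_k$. The second follows from the choice of $\omega_k$, since $b_k$ and the $y_j(t_k)$ are $o(t_k^{2/3-\nu})$. For the third, project on the horizontal plane. As $t_k^{-\delta/2}=o(k^{-2})$,
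\[
|\alpha_{kl}|\ge ck^{-2}\big(w_k|t-t_k|+w_l|t-t_l|\big)-Ct_l^{2/3+\nu}\ge ct_l^{-\frac13+\delta-30\nu}(t+t_l)-Ct_l^{2/3+\nu}.
\]
We used $w_k\ge w_l$ and $|t-t_k|+|t-t_l|\ge ct_l^{-10\nu}(t+t_l)$. The third bound follows since $\delta>31\nu$. The last assertion holds because $\frac23-\delta-15\nu>0.64$, and because heavy bodies are at least $\frac12t^{2/3-\nu}$ apart.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Let $F$ denote the force of this finite system. Map $y$ to $\tilde y$, where
\begin{align*}
\ddot{\tilde y}_k&=F_k(\alpha)+f_k[\alpha],&\tilde y_k(t_k)&=\dot{\tilde y}_k(t_k)=0,\\
\ddot{\tilde y}_j&=\sum_kF_{jk}-h_j+f_j[\alpha],&\tilde y_j(T_0)&=\dot{\tilde y}_j(T)=0,
\end{align*}
and $F_{jk}=\mu_k\alpha_{kj}/|\alpha_{kj}|^3$. A fixed point solves \eqref{pert}. We check that $\tilde y$ satisfies \eqref{set}.

For a light body, Lemma \ref{dist} gives
\[
\int_{T_0}^T|F_k|\le\frac C{|b_k|w_k}+Ct_k^{-1/3}\le Ct_k^{-\frac13+15\nu}.
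\]
The contribution of $f_k$ to $\tilde y_k$ is at most $C|t-t_k|/t_k$, as one sees by treating $t\ge t_k/2$ and $t\le t_k/2$ separately. Since $15\nu<\delta/2$, the bound for $\tilde y_k$ follows.

For a heavy body, \eqref{rel} and Lemma \ref{dist} give
\begin{equation}\label{err}
\int_{T_0}^T\big|F_{jk}-1_{j=j(k)}\pi_k\big|\le C\mu_k\Big(\frac{t_k^{-\delta/2}}{|b_k|w_k}+\frac{t_k^{-2/3+\nu}}{w_k}\Big)\le C\mu_kt_k^{-\frac13-\frac\delta4}.
\end{equation}
Fix $t\in[t_l,t_{l+1})$, and consider $\int_t^TF_{jk}$ in three cases.
\begin{itemize}
\item For $k\in\{l,l+1,n\}$, it is $O(\iota_l)$ by \eqref{kick} and \eqref{err}.
\item For $k<l$, Lemma \ref{dist} bounds it by $C\mu_kw_k^{-2}(t-t_k)^{-1}\le C\mu_kt^{-1/3-\delta}$.
\item For $l+1<k<n$, the interval $[t,T]$ contains $[t_{k-1},t_{k+1}]$, outside of which $|\pi_k|$ has integral at most $C\mu_kt_k^{-1/3-\delta}$. So it equals $1_{j=j(k)}P_k+O(\mu_kt^{-1/3-\delta/4})$.
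\end{itemize}
Now sum \eqref{imp} over the $k$ of the third case with $j(k)=j$. The first terms alternate in sign and decrease, so they add up to $O(\iota_l)$. The integrals add up to $\int_t^Th_j+O(\iota_l)$. Since $\sum\mu_k\le C$, we obtain
\[
|\dot{\tilde y}_j(t)|=\Big|\int_t^T\Big(\sum_kF_{jk}-h_j+f_j\Big)\Big|\le Ct^{-\frac13-5\nu}\le t^{-\frac13-4\nu}.
\]

Hence a fixed point exists. By the bounds on $\int|F_k|$ and $f_k$, all its velocities are at most $1$, so it is separated. Each position at time $T_0$ is bounded independently of $n$. Proposition \ref{limit} gives a limiting path that carries a multisoliton, and \eqref{set} gives the estimate on $\alpha_j-X_j$. Finally, by \eqref{orth},
\[
\limsup_{t\to\infty}\Big\|\sum_{k\ge k_0}R_k\Big\|_{H^1}^2\le C\sum_{k\ge k_0}k^{-2}<\eta^2
\]
for large $k_0$. This proves Theorem \ref{thm3}. \qed

\end{document}
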